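\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}

\newenvironment{proof}{\paragraph{\it Proof.}}{\hfill$\square$\vskip0.4cm}
\newenvironment{remark}{\paragraph{\it Remark.}}{\vskip0.4cm}
\newenvironment{example}{\paragraph{\it Example.}}{\vskip0.4cm}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Proj}{{\mathbf P}}
\newcommand{\cM}{{\bar M}}
\newcommand{\A}{{\cal A}}
\newcommand{\T}{{\cal T}}
\newcommand{\vol}{\mathop{\rm vol}\nolimits}
\newcommand{\av}{\mathop{\rm av}\nolimits}
\newcommand{\Ric}{\mathop{\rm Ric}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
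\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\begin{document}

\title{Hitchin maps from minimal volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a complete hyperk\"ahler manifold of real dimension $4n$ with a
circle action which rotates the holomorphic symplectic form and has a proper
non-negative moment map with finitely many critical values. Symplectic cutting
compactifies $M$ by a nef divisor $Z$. We show that the volume of a ball of
radius $r$ grows at least like $r^{2n}$. If it grows no faster, then $Z$ is
semiample and $M$ has a proper Lagrangian fibration over an affine cone, whose
central fibre is the downward Morse flow. This is a non-compact form of the
hyperk\"ahler SYZ conjecture. Nothing is assumed about the curvature of $M$ or
about its holomorphic functions.
\end{abstract}

\section{Introduction}

The moduli space of solutions of the self-duality equations on a Riemann
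surface carries three structures, all described by Hitchin in
\cite{hitchin1,hitchin2}. It has a complete hyperk\"ahler metric with a circle
action. In one complex structure it parametrizes Higgs bundles, and the
characteristic polynomial of the Higgs field makes it a completely integrable
system. In another it parametrizes representations of the fundamental group,
and traces make it an affine variety. The last two structures are constructed
from the moduli problem. One would like to know whether they are already
determined by the first.

Hausel \cite{hausel} compactified the moduli space by a method which uses
only the K\"ahler metric and the circle action. He observed that a multiple of
the divisor at infinity $Z$ is anticanonical, and he gave two proofs that $Z$
is nef. One rests on the Duistermaat--Heckman theorem and applies to any
manifold of this kind. The other rests on the Hitchin map and gives more,
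namely that $Z$ is semiample. Conversely, if $Z$ is semiample then its linear
systems produce a proper map to an affine variety. To recover the Hitchin map
from the metric is therefore an abundance problem for a nef anticanonical
divisor. Such divisors need not be semiample, as the blowup of the plane in
nine very general points shows.

The aim of this paper is to solve this problem. We prove that a complete
hyperk\"ahler manifold of real dimension $4n$, with a circle action like
Hitchin's, has a proper Lagrangian fibration if and only if its volume growth
is of order $r^{2n}$, which is the smallest possible. An equivalent condition
is that the $n$-th power of the first Chern class of the normal bundle of $Z$
vanishes. So the existence of a Hitchin map depends only on the topology of
the circle action.

For compact irreducible hyperk\"ahler manifolds the corresponding statement is
the hyperk\"ahler SYZ conjecture: a nef isotropic line bundle is semiample.
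It was proved recently by Engel and Mauri \cite{engel-mauri} and
independently in \cite{openai}. Engel and Mauri move in the moduli space of
compact hyperk\"ahler manifolds to a degenerating family, find a special
Lagrangian torus there, and rotate the complex structure. In the non-compact
case, elliptic fibrations have been recovered from the metric in real
dimension four, under hypotheses on the curvature
\cite{chen-chen,sun-zhang}. We know of no earlier result of this kind in higher
dimensions.

We borrow from the compact case the plan of looking for one special Lagrangian
torus in a rotated complex structure. Here, however, there is no period map and
no algebraic structure to begin with, and we work at infinity in a single
manifold. A maximum principle along quaternionic lines shows that the square
root of the moment map is plurisubharmonic. When the volume growth is minimal,
a criterion of Demailly \cite{demailly} then makes the rotated manifold affine.
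(Aguilar and Burns \cite{aguilar-burns} used this criterion in a similar way
for Grauert tubes.) The affine variety turns out to have a corner at infinity
where the volume form has logarithmic poles in every direction. We show that
the metric is almost flat near suitable points of this corner. This step plays
the role of Li's results on the generic region of a maximal degeneration
\cite{li}, but its proof is different, and rests on an elementary estimate for
logarithmic derivatives. The torus is found in the flat region, and Hausel's
compactification turns it into a fibration.

\section{Statement of results}
\label{results}

We first fix the class of manifolds. We write $\omega_I=g(I\cdot,\cdot)$, and
similarly for $J$ and $K$. The form $\sigma=\omega_J+i\omega_K$ is holomorphic
for $I$.

\begin{definition}
A {\em rotating hyperk\"ahler manifold} is a connected complete hyperk\"ahler
manifold $(M,g,I,J,K)$ of real dimension $4n>0$ with an effective circle action
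preserving $g$ and $I$, such that
\begin{enumerate}
\item $e^{i\theta}$ multiplies $\sigma$ by $e^{i\ell\theta}$, for some integer
$\ell\geq1$;
\item the generator of the action is $\ell I\nabla\mu$, where
$\mu:M\to[0,\infty)$ is proper, has minimum $0$, and has finitely many critical
values.
\end{enumerate}
A {\em Lagrangian torus} in $M$ is an $I$-complex submanifold, diffeomorphic to
$(S^1)^{2n}$, on which $\sigma$ vanishes.
\end{definition}

The second condition is the standing hypothesis of Section~3 of \cite{hausel}.
The smooth moduli spaces of Higgs bundles are examples. We shall see that the
circle action extends to $\C^*$, so that $(M,I)$ has a compactification
$\cM=M\cup Z$ by symplectic cutting. We denote by $L_Z$ the normal orbibundle
of $Z$, and by $N\subset M$ the downward Morse flow of $\mu$.

\begin{theorem}
Let $M$ be a rotating hyperk\"ahler manifold of real dimension $4n$. The limit
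$$\Theta=\lim_{r\to\infty} r^{-2n}\vol B(p,r)$$
exists in $(0,\infty]$, and the following are equivalent.
\begin{itemize}
\item[{\rm (a)}] $\Theta$ is finite.
\item[{\rm (b)}] $c_1(L_Z)^n=0$ in $H^{2n}(Z,\R)$.
\item[{\rm (c)}] $(M,J)$ is biholomorphic to a smooth affine variety
$V\subset\C^k$, on which the ratio of $1+\mu(v)$ and $(\log(2+|v|))^2$ lies
between two positive constants.
\item[{\rm (d)}] $M$ contains a Lagrangian torus.
\item[{\rm (e)}] There is a proper $\C^*$-equivariant holomorphic map
$\chi:(M,I)\to B$, with connected fibres, onto a normal affine cone of
dimension $n$.
\end{itemize}
\label{main}
\end{theorem}

The main implication is the one from (a) or (b) to (e). When the conditions
hold we also prove the following.

\begin{itemize}
\item The divisor $Z$ is semiample and $\chi$ extends to $\cM$. Every fibre of
$\chi$ is Lagrangian, the general fibre is a complex torus, and the fibre over
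the vertex is $N$ (Theorem~\ref{hitchinmap}).

\item The variety $V$ is log Calabi--Yau with maximal boundary. Its regular
functions are the $J$-holomorphic functions of at most exponential growth
(Theorem~\ref{affine}, Proposition~\ref{corner}).

\item The general fibre of $\chi$ is isotopic to the small real torus at any
corner of $V$ (Corollary~\ref{isotopy}).

\item The number $\Theta$ is determined by the cone $B$ and the volume of a
fibre (Corollary~\ref{theta}).

\item Every rotating hyperk\"ahler manifold equivariantly homeomorphic to $M$
also has a Hitchin map (Corollary~\ref{topological}).
\end{itemize}

Section~\ref{tools} states the results which we take from the literature. In
Section~\ref{moment} we prove the sharp estimate $|\nabla\mu|^2\leq2\mu$ and
deduce that (a) and (b) are equivalent. Section~\ref{betti} shows that (a) and
(c) are equivalent. Section~\ref{torus} proves that (a) implies (d). In
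Section~\ref{fibration} we show that (d) implies (b) and is equivalent to (e).
A flat toy example accompanies the argument.

\section{Tools from the literature}
\label{tools}

On a complex manifold we use the convention $dd^c=2i\partial\bar\partial$.

\subsection{Symplectic cuts}

Let $(M,\omega)$ be a connected K\"ahler manifold with an effective holomorphic
$\C^*$ action. Suppose that the circle preserves $\omega$ and has a proper
non-negative moment map $h$ with finitely many critical values. The downward
Morse flow $N$ is the union of the relatively compact $\C^*$ orbits. Put
$$\cM=\bigl((M\times\C)\setminus(N\times0)\bigr)/\C^*,\qquad
Z=(M\setminus N)/\C^*.$$
The following combines Lerman's construction \cite{lerman} with the
Duistermaat--Heckman theorem; see Section~3 of \cite{hausel}.

\begin{theorem}
$\cM=M\cup Z$ is a compact complex orbifold and $Z$ is a divisor in it. For
each $t$ above the critical values there is a K\"ahler form $\omega_t$ on
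$\cM$, whose volume is that of $\{h\leq t\}$ and whose class restricts to
$[\omega]$ on $M$. Moreover $[\omega_t]-[\omega_s]=2\pi(t-s)[Z]$.
\label{cut}
\end{theorem}

Thus $Z$ is nef. Let $\nu$ be its numerical dimension, the largest $j$ with
$[Z]^j\neq0$. For a nef class this is also the largest $j$ with
$[Z]^j[\omega_t]^{\dim M-j}>0$. So for large $t$ the volume of $\{h\leq t\}$
is a polynomial in $t$ of degree $\nu$.

\subsection{Non-negative Ricci curvature}

Let $M$ be complete with $\Ric\geq0$. Let $B'\subset B$ be concentric balls of
radii $r'<r$, and let $\av_B$ denote the average over $B$. We use the
Bishop--Gromov volume comparison and the following estimates
\cite{cheng-yau,saloff-coste}. The constants depend only on the dimension, the
ratio $r'/r$ and the exponent $\epsilon$.

\begin{itemize}
\item {\em Poincar\'e inequality.}
$\av_B|u-\av_Bu|^2\leq Cr^2\av_B|\nabla u|^2$.
\item {\em Mean value inequality.} If $u\geq0$ is subharmonic on $B$ and
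$\epsilon>0$, then $\sup_{B'}u\leq C(\av_Bu^\epsilon)^{1/\epsilon}$.
\item {\em Weak Harnack inequality.} There is $\epsilon>0$ such that
$(\av_{B'}u^\epsilon)^{1/\epsilon}\leq C\inf_{B'}u$ whenever $u\geq0$ is
superharmonic on $B$.
\item {\em Gradient estimate.} If $u$ is harmonic on $B$, then
$\sup_{B'}|\nabla u|\leq Cr^{-1}\sup_B|u|$.
\end{itemize}

On a K\"ahler manifold holomorphic functions are harmonic and
plurisubharmonic functions are subharmonic, so these estimates apply to them.

\subsection{Two criteria for algebraicity}

The first criterion is Theorem~$9.1'$ of \cite{demailly}.

\begin{theorem}[Demailly]
Let $V$ be a connected complex manifold of dimension $m$ with finite Betti
numbers, and let $\varphi$ be a smooth strictly plurisubharmonic exhaustion.
Suppose that $\int_V(dd^c\varphi)^m<\infty$, and that
$\Ric(dd^ce^\varphi)\geq-\frac12dd^c\psi$ for a smooth function $\psi$ with
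$\psi\leq C\varphi+C$. Then $V$ is an affine algebraic manifold, in such a way
that every holomorphic function $f$ with $\log|f|\leq C\varphi+C$ for some $C$
is regular.
\label{criterion}
\end{theorem}

The second is Kawamata's theorem, in the analytic form due to Nakayama and
Fujino. We need only the following special case of Theorem~4.8 of
\cite{fujino}.

\begin{theorem}[Kawamata, Nakayama, Fujino]
Let $X$ be a compact normal complex variety with quotient singularities, and
let $Z$ be a $\Q$-Cartier divisor with $K_X\sim_\Q-aZ$ for some $a\geq0$.
Suppose that the pullback of $Z$ to a K\"ahler resolution is nef, and that its
Iitaka dimension equals its numerical dimension. Then $Z$ is semiample.
\label{kawamata}
\end{theorem}

\section{The moment map $\mu$}
\label{moment}

From now on $M$ is a rotating hyperk\"ahler manifold.

\begin{notation} Let
\begin{itemize}
\item $m=2n$ be the complex dimension of $M$, and $p$ a point with $\mu(p)=0$,
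\item $\xi=\nabla\mu$, and $Q=\nabla\xi$ be the Hessian of $\mu$,
\item $\varphi=\sqrt{1+2\mu}$,
\item $\Omega=(\omega_I-i\omega_K)^n/n!$, a parallel $J$-holomorphic volume
form.
\end{itemize}
The operator $d^c$ and the word plurisubharmonic refer to $J$.
\end{notation}

Since $I\xi$ is a Killing field, $Q$ commutes with $I$. The form $\sigma$ is
closed and of type $(2,0)$, so ${\cal L}_{I\xi}\sigma=i\sigma$ gives
${\cal L}_\xi\sigma=\sigma$. Hence $\omega_J$ and $\omega_K$ are exact, $M$ is
not compact, and
\begin{equation}
QI=IQ,\qquad QJ+JQ=J,\qquad QK+KQ=K.
\label{hessian}
\end{equation}
It follows that $dd^c\mu=\omega_J$, as observed in \cite{hklr}, and that
$\Delta\mu=m$.

\begin{theorem}
The inequality $|\nabla\mu|^2\leq2\mu$ holds everywhere on $M$.
\label{sharp}
\end{theorem}

\begin{proof}
The curvature tensor is unchanged when $I$, $J$ or $K$ is applied to both
entries of either pair. So the first Bianchi identity for $v,Iv,Jv,Kv$ reads
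\begin{equation}
R(v,Iv,Iv,v)+R(v,Jv,Jv,v)+R(v,Kv,Kv,v)=0.
\label{bianchi}
\end{equation}
Put $e=\frac12|\xi|^2$. Then $\nabla e=Q\xi$, and since $I\xi$ is Killing,
$$\nabla^2e(v,v)=|Qv|^2-R(v,I\xi,I\xi,v).$$
By (\ref{bianchi}) the curvature term has trace zero on the quaternionic line
spanned by $\xi$. We apply the maximum principle on this line alone.

Fix $0<\epsilon<b$. For $0\leq t<b-\epsilon$ put
$$y=\Bigl(1-\frac{t+\epsilon}{b}\Bigr)^{-1}>1,\qquad h(t)=(t+\epsilon)y.$$
Then $h'=y^2$ and $hh''=2y^3(y-1)$. Since $(y+1)(2y^2-1)\geq2y^3$ for
$y\geq1$, we have
\begin{equation}
(2h'-1)(h'-1)\geq hh''.
\label{barrier}
\end{equation}
The set $\{\mu<b-\epsilon\}$ is relatively compact, and $e/h(\mu)$ tends to
zero at its boundary. Let $c$ be the maximum of $e/h(\mu)$ on this set, and
suppose that $c>1$.

At a maximum point $\xi\neq0$, and $e-ch(\mu)$ has a local maximum. So
$Q\xi=a\xi$ with $a=ch'$. By (\ref{hessian}) the vectors $\xi,I\xi,J\xi,K\xi$
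are eigenvectors of $Q$ with eigenvalues $a,a,1-a,1-a$. The trace of the
Hessian of $e-ch(\mu)$ on their span is therefore
$$2a^2+2(1-a)^2-2ch'-ch''|\xi|^2=2\bigl((2a-1)(a-1)-c^2hh''\bigr).$$
As $c>1$ we have $(2a-1)(a-1)>c^2(2h'-1)(h'-1)$. By (\ref{barrier}) the trace
is positive, which is impossible at a maximum. Thus $e\leq h(\mu)$. Now let
$b\to\infty$ and $\epsilon\to0$.
\end{proof}

The theorem says that $|\nabla\varphi|<1$. In particular
$\varphi\leq1+d(p,\cdot)$, and
\begin{equation}
dd^c\varphi=\frac{\omega_J-d\varphi\wedge d^c\varphi}{\varphi}>0,\qquad
\Delta\varphi=\frac{m-|\nabla\varphi|^2}{\varphi}.
\label{phi}
\end{equation}
Along the flow of $\xi$ we have $0\leq d\varphi/ds\leq\varphi$. So this flow is
complete, and the circle action extends to an $I$-holomorphic action of $\C^*$.
Theorem~\ref{cut} now applies with $h=\ell\mu$.

\begin{proposition}
The function $R^{-m}\vol\{\varphi\leq R\}$ is increasing. Its limit
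$\Theta\in(0,\infty]$ satisfies
$$\Theta=\frac1{m!}\int_M(dd^c\varphi)^m
=\lim_{r\to\infty}r^{-m}\vol B(p,r).$$
If $\Theta$ is finite, then $d(p,\cdot)\leq C\varphi$.
\label{volume}
\end{proposition}

\begin{proof}
On a regular level $\{\varphi=R\}$ the forms $d^c\varphi$ and $dd^c\varphi$
restrict to $d^c\mu/R$ and $\omega_J/R$. Applying Stokes' theorem twice,
$$\int_{\varphi\leq R}(dd^c\varphi)^m=R^{-m}\int_{\varphi\leq R}\omega_J^m.$$
With (\ref{phi}) this proves the monotonicity and the first equality.

Since $B(p,r)\subset\{\varphi\leq1+r\}$, we have
$\limsup r^{-m}\vol B(p,r)\leq\Theta$. The flow of $\xi$ for time $s$
multiplies volumes by $e^{ms}$. Its speed is at most $\varphi$, so it moves the
points of $\{\varphi\leq R\}$ a distance at most $Re^s$. If $D$ is the diameter
of $\{\varphi\leq R\}$, then
$$\vol B(p,D+Re^s)\geq e^{ms}\vol\{\varphi\leq R\}.$$
Letting first $s$ and then $R$ tend to infinity gives
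$\liminf r^{-m}\vol B(p,r)\geq\Theta$.

Now let $\Theta$ be finite. Suppose that $d(p,x)=r$ and $\varphi(x)\leq r/4$.
The balls $B(x,r/4)$ and $B(p,r/2-1)$ are disjoint and lie in
$\{\varphi\leq r/2\}$. The second ball and this sublevel set both have volume
$(\Theta+o(1))(r/2)^m$. Hence $\vol B(x,r/4)=o(r^m)$. But volume comparison
gives
$$\vol B(x,r/4)\geq8^{-4n}\vol B(x,2r)\geq8^{-4n}\vol B(p,r).$$
These statements are incompatible for large $r$.
\end{proof}

\begin{corollary}
The numerical dimension of $Z$ satisfies $\nu\geq n$. Each of the conditions
{\rm (a)} and {\rm (b)} of Theorem~\ref{main} is equivalent to $\nu=n$.
\label{nu}
\end{corollary}

\begin{proof}
By Theorem~\ref{cut} the volume of $\{\varphi\leq R\}$ is asymptotic to a
positive multiple of $R^{2\nu}$. So $\nu\geq n$, with equality exactly when
$\Theta<\infty$. As $Z$ and $L_Z$ are nef, both $\nu\leq n$ and (b) are
equivalent to the vanishing of
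$[Z]^{n+1}[\omega_t]^{n-1}=\int_Zc_1(L_Z)^n\omega_t^{n-1}$.
\end{proof}

\begin{example}
Let $E$ be an elliptic curve and let $M_{toy}=T^*E=E\times\C$ with its flat
metric. The circle rotates the coordinate $\zeta$ on $\C$. Then $\ell=1$ and
$\mu=\frac12|\zeta|^2$, so equality holds in Theorem~\ref{sharp}. Here
$\cM_{toy}=E\times\Proj^1$ and $\Theta=\pi\vol(E)$.
\end{example}

\section{The affine variety $V$}
\label{betti}

In this section $V$ is the complex manifold $(M,J)$. Let $\A$ be the ring of
holomorphic functions $f$ on $V$ with $|f|\leq e^{C\varphi}$ for some $C$. When
$\Theta$ is finite, Proposition~\ref{volume} shows that these are the functions
of at most exponential growth in the distance. We need a standard comparison.

\begin{lemma}
Let $u$ and $v$ be smooth plurisubharmonic functions on $V$. If $v$ is an
exhaustion and $u\leq Cv$ with $C>0$, then
$\int_V(dd^cu)^m\leq(C+1)^m\int_V(dd^cv)^m$.
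\label{compare}
\end{lemma}

\begin{proof}
Given a compact set, choose a constant $a$ so that $u+a>(C+1)v+1$ on it. A
regularized maximum of $u+a$ and $(C+1)v$ is plurisubharmonic. It equals the
first function on the given set and the second outside a larger compact set.
The inequality follows from Stokes' theorem.
\end{proof}

\begin{theorem}
Conditions {\rm (a)} and {\rm (c)} of Theorem~\ref{main} are equivalent. When
{\rm (a)} holds, $V$ is an affine variety with coordinate ring $\A$, and
$\Omega$ is algebraic.
\label{affine}
\end{theorem}

\begin{proof}
On an affine variety the function $\log(1+|v|^2)$ has finite Monge--Amp\`ere
mass. So (c) implies (a), by Lemma~\ref{compare} and
Proposition~\ref{volume}.

Assume (a). The Betti numbers of $M$ are finite, because $\mu$ is proper with
finitely many critical values. By (\ref{phi}) the K\"ahler form
$\beta=dd^ce^\varphi$ satisfies $\beta\leq2e^\varphi\omega_J$. Since $\omega_J$
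is Ricci-flat, $\Ric(\beta)=-\frac12dd^c\psi$ with
$\psi=\log(\beta^m/\omega_J^m)\leq m\varphi+m\log2$. So
Theorem~\ref{criterion} makes $V$ an affine variety with $\A\subset\C[V]$.

We show next that $\A$ separates points. Given $x\neq x'$, choose a compactly
supported function $\eta$ which equals $m\log|z|^2$ in local coordinates at $x$
and $x'$ and is smooth elsewhere. Choose a compactly supported smooth function
$f_0$ which is $1$ near $x$ and $0$ near $x'$. For large $k$ we have
$dd^c(k\varphi+\eta)\geq dd^c\varphi$. H\"ormander's $L^2$ estimate, applied to
the $(m,1)$-form $\bar\partial f_0\wedge\Omega$ on the Stein manifold $V$,
gives $f_1$ with $\bar\partial f_1=\bar\partial f_0$ and
$\int|f_1|^2e^{-k\varphi-\eta}<\infty$. Then $f=f_0-f_1$ is holomorphic,
separates $x$ and $x'$, and satisfies $\int|f|^2e^{-k\varphi}<\infty$. By
volume comparison and Proposition~\ref{volume}, the unit ball about a point has
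volume at least $c\varphi^{-4n}$. The mean value inequality on unit balls shows
that $f\in\A$.

Since $V\times V$ is Noetherian, finitely many elements of $\A$ separate the
points of $V$. They define a morphism which is birational onto its image. So
any $f\in\C[V]$ can be written as $a/b$ with $a,b\in\A$. Fix a point $o$ with
$b(o)\neq0$. For a suitable $C$ and all $r\geq1$, the function $v=Cr-\log|b|$
is non-negative and superharmonic on $B(o,4r)$, and $v(o)=O(r)$. On this ball
$\log^+|f|\leq v+O(r)$. Apply the weak Harnack inequality to the truncations of
$v$, and then the mean value inequality to $\log^+|f|$. This gives
$\log^+|f|=O(r)$ on $B(o,r)$. Therefore $\A=\C[V]$.

If $f_1,\dots,f_m\in\A$, the gradient estimate on unit balls shows that the
holomorphic function $df_1\wedge\dots\wedge df_m/\Omega$ lies in $\A$. Hence
$\Omega$ is algebraic.

It remains to estimate $\varphi$. Embed $V$ in $\C^k$ and let
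$\pi:V\to\C^m$ be a general linear projection. It is finite, and
$|v|\leq C(1+|\pi(v)|)$. Put $\tau=\log(1+|\pi|^2)$. Then $\tau\leq C\varphi$,
because the coordinates lie in $\A$. Lemma~\ref{compare}, with
$u=\varphi+\tau$ and $v=\varphi$, gives
$\int_Vdd^c\varphi\wedge(dd^c\tau)^{m-1}<\infty$. Let $\Phi$ be the sum of
$\varphi$ over the fibres of $\pi$, counted with multiplicity. It is a
continuous positive plurisubharmonic function on $\C^m$. By Stokes' theorem
$$\int_{|z|<r}dd^c\Phi\wedge\frac{(dd^c|z|^2)^{m-1}}{(1+r^2)^{m-1}}
=\int_{|z|<r}dd^c\Phi\wedge\bigl(dd^c\log(1+|z|^2)\bigr)^{m-1},$$
and the right hand side is bounded. So $\Delta\Phi$ has mass $O(r^{2m-2})$ on
the ball of radius $r$, and the spherical means of $\Phi$ are $O(\log r)$. As
$\Phi$ is positive and subharmonic, $\Phi=O(\log|z|)$. Hence
\begin{equation}
C^{-1}(1+\tau)\leq\varphi\leq C(1+\tau),
\label{growth}
\end{equation}
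which is (c).
\end{proof}

Choose a smooth projective compactification $Y$ of $V$ such that
$D=Y\setminus V$ is a simple normal crossing divisor and $\pi$ extends to a
morphism $Y\to\Proj^m$.

\begin{definition}
A {\em corner} of $V$ is a point of $Y$ which lies on $m$ components of $D$,
along each of which $\Omega$ has a simple pole.
\end{definition}

\begin{proposition}
If $\Theta$ is finite, then $\Omega$ has at most simple poles along $D$, and
$V$ has a corner.
\label{corner}
\end{proposition}

\begin{proof}
Cover $D$ by finitely many small polydiscs in which
$D=\{z_1\cdots z_j=0\}$, and put $x_i=-\log|z_i|$. Since $\pi$ is proper, the
preimage of the hyperplane at infinity has support $D$. So by (\ref{growth})
the function $\varphi$ is comparable to $1+x_1+\dots+x_j$. Up to a unit,
$\Omega$ equals $z_1^{b_1-1}\cdots z_j^{b_j-1}dz_1\wedge\dots\wedge dz_m$ with
integers $b_i$. In the variables $x_i$ the volume form therefore has density
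comparable to $\prod e^{-2b_ix_i}$.

If some $b_i$ is negative, the volume of $\{\varphi\leq R\}$ grows
exponentially, which is excluded. So the polydisc contributes $O(R^s)$ to this
volume, where $s$ is the number of $b_i$ equal to zero. Since $\Theta>0$, we
must have $s=m$ in some polydisc.
\end{proof}

\begin{example}
For $M_{toy}$ the variety $V$ is $\C^*\times\C^*$, the space of rank one local
systems on $E$. The function $\mu$ is a positive definite quadratic form in
$\log|z_1|$ and $\log|z_2|$, and $\Omega$ is a multiple of
$dz_1\wedge dz_2/z_1z_2$.
\end{example}

\section{The Lagrangian torus $T$}
\label{torus}

Throughout this section $\Theta$ is finite. Near a corner we know the volume
form of $g$ up to a bounded factor. To control $g$ itself it is then enough to
bound the forms $dz_i/z_i$ from above. The next lemma does this. The important
point is that its bound does not depend on the radius $\Lambda$.

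\begin{lemma}
For every $A>0$ there is $C>0$, and for every $\Lambda\geq1$ there is then
$\delta>0$, with the following property. Let $f$ be holomorphic on $V$, and put
$u=\frac12\log(1+|f|^2)$. Suppose that
$$u(x)\geq\delta^{-1},\qquad \av_{B(x,16\Lambda)}|\nabla u|^2\leq A,\qquad
\av_{B(x,16\Lambda)}\Delta u\leq\delta.$$
Then $f$ has no zeros in $B(x,\Lambda)$, and $|df/f|\leq C$ there.
\label{logder}
\end{lemma}

\begin{proof}
Write $B_j=B(x,j\Lambda)$ and $\bar u=\av_{B_{16}}u$. Constants $C$ depend only
on $A$ and $n$, while constants $C_\Lambda$ may also depend on $\Lambda$. We
assume $\delta\leq1/\Lambda$.

The function $u$ is subharmonic. By the Poincar\'e and mean value inequalities,
$u\leq\bar u+C\Lambda$ on $B_{12}$. In particular
\begin{equation}
\bar u\geq\delta^{-1}-C\Lambda.
\label{large}
\end{equation}
Since $|f|\leq e^u$, the gradient estimate for $f$ gives
\begin{equation}
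|\nabla e^u|\leq|df|\leq C_\Lambda e^{\bar u}\quad\mbox{on }B_{10}.
\label{lipschitz}
\end{equation}

Choose a smooth domain $U$ with $B_8\subset U\subset B_{10}$. Let $h$ be the
harmonic function on $U$ with boundary values $u$, and put $w=h-u\geq0$. Let
$G$ solve $\Delta G=-1$ on $U$ with zero boundary values. We claim that
$G\leq C\Lambda^2$. Indeed, let $\rho$ be the distance from a point which is
$20\Lambda$ away from $x$. Laplacian comparison gives
$\Delta\rho^{-4n}\geq8n\rho^{-4n-2}$ weakly on $U$. So
$G+C\Lambda^{4n+2}\rho^{-4n}$ is subharmonic, and the claim follows from the
maximum principle. Green's formula $\int_Uw=\int_UG\Delta u$ and volume
comparison now give
\begin{equation}
\av_{B_8}w\leq C\Lambda^2\delta.
\label{small}
\end{equation}
Hence $\av_{B_8}|h-\bar u|\leq C\Lambda$. As $h$ is harmonic,
$|h-\bar u|\leq C\Lambda$ on $B_6$ and $|\nabla h|\leq C$ on $B_4$.

Together with (\ref{lipschitz}), this bounds the gradient of
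$e^{-w}=e^ue^{-h}$ by $C_\Lambda$ on $B_4$. If $w\geq1$ at some point of $B_2$,
then $w\geq\frac12$ on a ball of radius $1/C_\Lambda$ about that point. By
volume comparison this contradicts (\ref{small}) when $\delta$ is small. So
$w\leq1$ on $B_2$, and therefore $|u-\bar u|\leq C\Lambda$ on $B_2$.

By (\ref{large}) it follows that $|f|\geq1$ on $B_2$ when $\delta$ is small.
Then $\log|f|$ is harmonic on $B_2$ and differs from the constant $\bar u$ by at
most $C\Lambda$. The gradient estimate gives $|\nabla\log|f||\leq C$ on $B_1$.
\end{proof}

Fix a corner. Choose rational functions $z_1,\dots,z_m$ on $Y$ which are local
coordinates there and define the components of $D$. Put $w_i=-\log z_i$. After
rescaling the $z_i$, these identify an open subset of $V$ with
$$\{w\in\C^m/2\pi i\Z^m:\ \Re w_i>0\mbox{ for all }i\},$$
and on it the volume form of $g$ is comparable to that of the Euclidean metric
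$g_0$.

\begin{proposition}
There are points $x_k$ in this chart, with all $\Re w_i(x_k)\to\infty$, such
that in the coordinates $w-w(x_k)$ the hyperk\"ahler structure of $M$ converges
to one with constant coefficients. The convergence is smooth on compact subsets
of $\C^m/2\pi i\Z^m$.
\label{flat}
\end{proposition}

\begin{proof}
Write $z_i=f_i/f_{m+i}$ with $f_1,\dots,f_{2m}\in\A$. Each $f_j$ has a Laurent
expansion at the corner, with exponents bounded below. Choose
$a\in(0,\infty)^m$ with entries linearly independent over $\Q$. Among the
exponents $\alpha$ occurring in $f_j$, exactly one minimizes
$\langle\alpha,a\rangle$. If $P$ is a small closed cube about $a$ and $R$ is
large, the corresponding monomial dominates the expansion on
$$\T_R=\{w:\Re w\in RP\}.$$
So $|f_j|\geq e^{-C_1R}$ on $\T_R$ for all $j$. Also $\vol\T_R\geq cR^m$, and
$\varphi\leq CR$ on $\T_R$ by (\ref{growth}). Put
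$$u_j=\tfrac12\log\bigl(1+|e^{(C_1+1)R}f_j|^2\bigr).$$
Then $u_j$ is subharmonic, $0\leq u_j\leq C(R+\varphi)$ on $M$, and
$u_j\geq R$ on $\T_R$.

The $16R$-neighbourhood of $\T_R$ lies in $\{\varphi\leq C_2R\}$ for some
$C_2$. Let $\eta\geq0$ be a fixed smooth function of $\varphi/R$, equal to $1$
on this set and to $0$ where $\varphi\geq2C_2R$. By (\ref{phi}) we have
$|\Delta\eta|\leq CR^{-2}$, and the support of $\eta$ has volume $O(R^m)$.
Hence
$$\int\eta\,\Delta u_j=\int u_j\Delta\eta\leq CR^{m-1},\qquad
2\int\eta|\nabla u_j|^2\leq\int\eta\,\Delta(u_j^2)
=\int u_j^2\Delta\eta\leq CR^m.$$
Put $F=\sum_j(|\nabla u_j|^2+R\Delta u_j)\geq0$. Balls of radius $r$ whose
centres are at distance at most $r$ have volumes within a factor $2^{4n}$ of
each other. So for $1\leq\Lambda\leq R$ Fubini's theorem gives
$$\int_{x\in\T_R}\av_{B(x,16\Lambda)}F\leq2^{4n}\int\eta F\leq CR^m.$$
Thus some $x\in\T_R$ has $\av_{B(x,16\Lambda)}F\leq A$, where $A$ is independent
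of $\Lambda$ and $R$.

Take $\Lambda=k$, and take $R=R_k\geq k^2$ so large that Lemma~\ref{logder}
applies to each function $e^{(C_1+1)R}f_j$. We obtain $x_k\in\T_{R_k}$ such
that $|dz_i/z_i|\leq C$ on $B(x_k,k)$, with $C$ independent of $k$. At the
points of the chart which lie in this ball we then have $g\geq C^{-1}g_0$.
Since the volume forms are comparable, we have in fact
\begin{equation}
C^{-1}g_0\leq g\leq Cg_0
\label{bilipschitz}
\end{equation}
at these points. For large $k$, a straight segment from $x_k$ of Euclidean
length less than $k/\sqrt C$ stays in the chart. By (\ref{bilipschitz}) it
cannot reach the boundary of $B(x_k,k)$. So, after lifting to $\C^m$,
(\ref{bilipschitz}) holds on the Euclidean ball of radius $k/\sqrt C$ about
$w(x_k)$.

A Ricci-flat K\"ahler metric which satisfies (\ref{bilipschitz}) on the unit
ball of $\C^m$ has all its derivatives bounded on the ball of radius
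$\frac12$, in terms of $C$, $m$ and the order. This is the standard interior
estimate; see Section~3 of \cite{hein-tosatti}. After rescaling, it shows that
the derivatives of $g$ of order $s\geq1$ are $O(k^{-s})$ on half of our ball.
The tensors $I$ and $K$ are bounded and parallel, so their derivatives also
tend to zero. We pass to a subsequence along which their values, and those of
$g$, converge at $x_k$.
\end{proof}

A submanifold of real dimension $m$ is {\em special Lagrangian} if $\omega_J$
and $\Im\Omega$ vanish on it. The next lemma is a form of an observation of
Hitchin \cite{hitchin3}.

\begin{lemma}
A compact submanifold $T\subset M$ of real dimension $m$ is special Lagrangian
if and only if it is $I$-complex and $\sigma|_T=0$.
\label{rotate}
\end{lemma}

\begin{proof}
On an $I$-complex $m$-plane on which $\sigma$ vanishes, $\Omega$ restricts to
$\omega_I^n/n!$, which is the volume form. This proves one direction. The
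unitary group of $J$ is transitive on $\omega_J$-Lagrangian planes, so it also
shows that $\Omega$ has modulus one on all of these.

If $T$ is special Lagrangian, we can therefore orient it so that $\Omega|_T$ is
its volume form. As $\omega_K$ is exact,
$$\vol(T)=\int_T\Omega=\int_T\omega_I^n/n!.$$
So equality holds in Wirtinger's inequality, and $T$ is $I$-complex. The form
$\sigma|_T$ has type $(2,0)$ and real part zero, so it vanishes.
\end{proof}

\begin{theorem}
If $\Theta$ is finite, then for each corner $M$ contains a Lagrangian torus
isotopic to $\{|z_1|=\dots=|z_m|=\epsilon\}$.
\label{existence}
\end{theorem}

\begin{proof}
We perturb a flat torus, as in \cite{zhang}. Use the translated coordinates of
Proposition~\ref{flat}, and let $T_0=\{\Re w=0\}$. For each $k$ the forms
$\omega_J$ and $\omega_K$ are exact. So their constant limits have zero periods
on $T_0$, and hence vanish on it. In the limit the tangent space $W$ of $T_0$
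thus satisfies $JW=KW=W^\perp$, whence $IW=W$. So $T_0$ is special Lagrangian
for the limit structure.

For a small map $s:T_0\to\R^m$ of class $C^{1,\alpha}$ and mean zero, let
$\iota_s$ be the embedding of $T_0$ as the graph of $s$. For $k\leq\infty$ put
$$\Psi_k(s)=(\iota_s^*\omega_J,\ \iota_s^*\Im\Omega),$$
computed in the $k$-th structure. Both forms are exact. For finite $k$ this is
because $\omega_J$ and $\omega_K$ are exact and every term of $\Im\Omega$
contains $\omega_K$. For $k=\infty$ it is because they vanish when $s=0$. We
regard $\Psi_k$ as a map to the Banach space of pairs of exact forms of degrees
$2$ and $m$ and of class $C^{0,\alpha}$.

Identify $s$ with a $1$-form $\gamma$ on $T_0$ by means of the limit form
$\omega_J$. The derivative of $\Psi_\infty$ at $0$ is
$\gamma\mapsto(d\gamma,\pm d{*}\gamma)$ \cite{mclean}. The harmonic forms on the
flat torus $T_0$ are the constant ones, so by Hodge theory this derivative is
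an isomorphism. Now $\Psi_\infty(0)=0$, and $\Psi_k\to\Psi_\infty$ in $C^1$
near $0$. By the inverse function theorem $\Psi_k$ has a zero near $0$ for
large $k$. Its graph is special Lagrangian, and is smooth by elliptic
regularity. By Lemma~\ref{rotate} it is a Lagrangian torus.
\end{proof}

\begin{example}
In $M_{toy}$ no perturbation is needed. The functions $\log|z_1|$ and
$\log|z_2|$ are real linear coordinates on the $\zeta$-plane, so the tori on
which they are constant are the elliptic curves $E\times\{\zeta\}$.
\end{example}

\section{The Hitchin map $\chi$}
\label{fibration}

We return to the complex structure $I$ and to the compactification $\cM$. For
Hitchin's space of rank two Higgs bundles the following formula is in
\cite{hausel}.

\begin{lemma}
The canonical divisor of $\cM$ is $-(n\ell+1)Z$.
\label{canonical}
\end{lemma}

\begin{proof}
The action is effective, so the general orbit has trivial stabilizer. Let $S$
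be a slice transverse to such an orbit in $M\setminus N$. Near the
corresponding point of $Z$ we have coordinates $(s,t)\in S\times\C$, in which
$Z=\{t=0\}$ and $(s,t)$ is the point $t^{-1}\cdot s$ of $M$ for $t\neq0$. The
form $\sigma^n$ has weight $n\ell$ and no zeros on $M$. It is therefore
$t^{-n\ell-1}dt$ times a volume form on $S$.
\end{proof}

In the compact case, whether a Lagrangian torus is a fibre was a question of
Beauville, treated in \cite{greb-lehn-rollenske,hwang-weiss}. Here the nef
divisor $Z$ makes the argument short.

\begin{proposition}
If $M$ contains a Lagrangian torus, then the Iitaka dimension and the numerical
dimension of $Z$ are both equal to $n$.
\label{abundant}
\end{proposition}

\begin{proof}
By Lemma~\ref{rotate} and McLean's theorem \cite{mclean}, the torus moves in a
smooth family of Lagrangian tori whose normal fields correspond to the harmonic
$1$-forms. The wedge product of a basis of these forms has non-zero integral,
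so they are independent at some point. Hence the family covers a non-empty open
subset of $M$.

Let $\hat M\to\cM$ be a K\"ahler resolution which is an isomorphism over $M$,
and let $\kappa$ be a K\"ahler class on it. The Douady space of $\hat M$ has
countably many irreducible components. By \cite{fujiki} each is compact and
bimeromorphic to a K\"ahler manifold. So some component contains one of our
tori $T$ and sweeps out $\hat M$. Its dimension is at least $n$. The normal
bundle of $T$ is $\Omega^1_T$, so its dimension is also at most
$h^0(T,\Omega^1_T)=n$.

Let $X$ be a K\"ahler resolution of this component, and let $U$ be the
normalization of the universal family over $X$. We have surjective maps
$$q:U\to X,\qquad e:U\to\hat M.$$
The fibres of $q$ are connected and of pure dimension $n$, and $e$ is finite on
each of them. Let $Z_U$ be the pullback of $Z$ to $U$. It is an effective nef
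$\Q$-Cartier divisor which misses the general fibre of $q$.

Every fibre, with suitable positive multiplicities, is homologous to the
general one. Since $Z_U$ is nef, it follows that
\begin{equation}
Z_U\cdot F\cdot e^*\kappa^{n-1}=0
\label{degree}
\end{equation}
for each irreducible component $F$ of each fibre. An effective $\Q$-Cartier
divisor which satisfies (\ref{degree}) contains every such $F$ which it meets.
By connectedness it contains every fibre which it meets.

The components of $Z_U$ map onto prime divisors $\Delta_j$ of $X$. Let $a_j$ be
the largest numbers for which $Z'=Z_U-\sum a_jq^*\Delta_j$ is effective. Then
$Z'$ also satisfies (\ref{degree}). It does not contain the general fibre over
any $\Delta_j$, so it misses that fibre. Hence $Z'=0$, and $Z_U=q^*\Delta$ with
$\Delta=\sum a_j\Delta_j$.

The divisor $\Delta$ is nef because its pullback is \cite{paun}. Its numerical
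dimension is $\nu$, so $\nu\leq\dim X=n$. By Corollary~\ref{nu} we have
$\nu=n$, that is $\Delta^n>0$. Thus $\Delta$ is big \cite{demailly-paun}.
Pullback by a surjective morphism of compact normal varieties preserves the
Iitaka dimension, so that of $Z$ is $n$.
\end{proof}

\begin{theorem}
If $M$ contains a Lagrangian torus, then $Z$ is semiample. The associated
fibration $\bar\chi:\cM\to\bar B$ restricts to a proper equivariant map
$\chi:M\to B$, with connected fibres, onto a normal affine cone of dimension
$n$. All fibres of $\chi$ are Lagrangian, the general fibre is a complex torus,
and the fibre over the vertex is $N$.
\label{hitchinmap}
\end{theorem}

\begin{proof}
Semiampleness follows from Lemma~\ref{canonical}, Proposition~\ref{abundant}
and Theorem~\ref{kawamata}. We obtain an equivariant map $\bar\chi$, with
connected fibres, onto a normal projective variety $\bar B$ of dimension $n$.
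Moreover $Z=\bar\chi^*H$ for an effective ample $\Q$-divisor $H$. So
$B=\bar B\setminus H$ is affine and $\chi:M\to B$ is proper.

The ring $\C[B]$ is graded by the weights of $\C^*$. Fix $t$ above the critical
values of $\mu$. For $x\in M$, the point $\lambda\cdot x$ lies in the compact
set $\{\mu\leq t\}$ once $|\lambda|$ is small. So a function of negative weight
is zero. A function of weight zero attains its maximum modulus, and is
constant. Therefore $B$ is a cone. Its vertex is its only relatively compact
orbit, and $\chi$ is proper, so the fibre over the vertex is $N$.

Let $F$ be a component of a fibre. The pullback of $\sigma$ to a K\"ahler
resolution of $F$ is holomorphic and exact, hence zero. As $\dim F\geq n$, we
conclude that $F$ is Lagrangian. A general fibre is smooth with trivial normal
bundle, and so with trivial cotangent bundle. Being compact and K\"ahler, it is
a complex torus.
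\end{proof}

The last paragraph of the proof applies to any map as in (e), so (e) implies
(d). Theorem~\ref{hitchinmap} is the converse. Theorem~\ref{existence} shows
that (a) implies (d), and Proposition~\ref{abundant} shows that (d) implies
$\nu=n$. Together with Proposition~\ref{volume}, Corollary~\ref{nu} and
Theorem~\ref{affine}, this completes the proof of Theorem~\ref{main}.

In the following corollaries $M$ satisfies the conditions of
Theorem~\ref{main}. For character varieties, statements like the first one
belong to the geometric $P=W$ conjecture; see \cite{mauri-mazzon-stevenson}.

\begin{corollary}
The general fibre of $\chi$ is isotopic in $M$ to the torus
$\{|z_1|=\dots=|z_m|=\epsilon\}$ at any corner of $V$.
\label{isotopy}
\end{corollary}

\begin{proof}
The deformations of the torus of Theorem~\ref{existence} cover an open set.
Each lies in a fibre of $\chi$, since $B$ is affine. One which passes through a
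general point is a whole smooth fibre.
\end{proof}

\begin{corollary}
If $F$ is a general fibre of $\chi$ and $Z=\bar\chi^*H$, then
$$\Theta=\frac{(\pi\ell)^n}{n!}\,(H^n)\vol(F).$$
If $B=\C^n$ with weights $d_1,\dots,d_n$, then $(H^n)=1/(d_1\cdots d_n)$.
\label{theta}
\end{corollary}

\begin{proof}
By Theorem~\ref{cut} the leading term of $\vol\{\mu\leq t\}$ is
$$\frac{(2\pi\ell t)^n}{n!}\cdot\frac{[Z]^n[\omega_s]^n}{n!}
=\frac{(2\pi\ell t)^n}{n!}\,(H^n)\vol(F).$$
Put $t=(R^2-1)/2$ and use Proposition~\ref{volume}. In the last case $\bar B$
is the weighted projective space $\Proj(d_1,\dots,d_n,1)$, and $H$ is the
divisor of its last coordinate.
\end{proof}

\begin{corollary}
Let $M'$ be a rotating hyperk\"ahler manifold which is $S^1$-equivariantly
homeomorphic to $M$. Then $M'$ satisfies all the conditions of
Theorem~\ref{main}. In particular this holds for every rotating hyperk\"ahler
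structure on the $S^1$-manifold underlying a smooth moduli space of Higgs
bundles.
\label{topological}
\end{corollary}

\begin{proof}
The ring $H^*(Z,\R)$ is the direct limit of the equivariant cohomology rings of
the complements of compact invariant subsets of $M$. Up to sign, $c_1(L_Z)$ is
the image of the generator of $H^2(BS^1)$. So (b) is invariant under
equivariant homeomorphisms. The moduli spaces of Higgs bundles satisfy (d),
because the general fibre of the Hitchin map is a Lagrangian torus
\cite{hitchin2}.
\end{proof}

\begin{remark}
1. Some hypothesis on the growth is needed for $Z$ to be semiample. Let $L$ be
a flat unitary line bundle of infinite order on an elliptic curve. The total
space of $L\oplus L^{-1}\oplus{\cal O}$, with fibre coordinates $x,y,\zeta$ of
weights $1,1,2$, is a flat rotating hyperk\"ahler manifold with $n=2$ and
$\nu=3$. All its holomorphic functions are functions of $xy$ and $\zeta$. So it
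has no proper map to an affine variety.

2. The circle action is needed too. Let $n\geq2$, and divide quaternionic
$n$-space by a lattice in a general real subspace of dimension $2n$. The
quotient has volume growth $r^{2n}$. Its compact minimal submanifolds of
dimension $2n$ are the translates of the obvious torus, and this torus is not
complex for any of the complex structures.

3. At the other extreme, $\nu=2n$, the divisor $Z$ is nef and big.
Theorem~\ref{kawamata} then shows at once that $M$ is a symplectic resolution
of an affine cone. Products realize all the values $n<\nu<2n$. We do not know
whether such a value can occur when $M$ is simply connected with irreducible
holonomy.
\end{remark}

\end{document}
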